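\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\brho}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Uniform-in-Time Propagation of Chaos for Conservative Riesz Flows with Noise in the Full Range $0<s<d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove propagation of chaos in relative entropy, with an algebraic rate and uniformly in time, for Brownian particles in $\R^d$, $d\ge2$, interacting through the conservative Riesz force $J\nabla|x|^{-s}$ with $J$ antisymmetric. The result holds without cutoff for every $0<s<d$. It settles the Coulomb and super-Coulomb range $s\ge d-2$, which the modulated energy and modulated free energy methods leave open. The proof combines logarithmic derivative estimates for the limit density, obtained from the parabolic maximum principle as in \cite{CFGW}, with observables that are invariant under the fast rotation of nearby particles.
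\end{abstract}

\tableofcontents

\section{Introduction}

This article is about $N$ identical particles in $\R^d$, $d\ge 2$, driven by independent standard Brownian motions $W^i$ and by a conservative Riesz force:
\begin{equation}\label{particles}
\ud X^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\ud t+\sqrt{2\sigma}\ud W^i_t,\qquad K=J\nabla g,\quad g(x)=|x|^{-s}.
\end{equation}
Here $0<s<d$, the viscosity $\sigma>0$ is fixed, and $J$ is a real antisymmetric matrix. The force has size $|x|^{-s-1}$, so it is not locally integrable once $s\ge d-1$. Its structure is summarized by
\begin{equation}\label{structure}
K(-x)=-K(x),\qquad \operatorname{div}K=0,\qquad x\cdot K(x)=0 .
\end{equation}
For $d=2$, \eqref{particles} is the vortex model for the viscous generalized surface quasi-geostrophic equations. For $d\ge3$ and $s=d-2$, the potential $g$ is the Coulomb potential.

As $N\to\infty$, the particles are expected to become independent, with a common density solving
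\begin{equation}\label{limit}
\partial_t\brho+u\cdot\nabla\brho=\sigma\Delta\brho,\qquad u=K*\brho:=J\,g*\nabla\brho .
\end{equation}
This limit is known for all $s<d$ when there is no noise \cite{Ser20,NRS}. With noise it is known for $s<d-2$ \cite{RS23}, and for larger $s$ if $K$ is replaced by the gradient force $-\nabla g$ \cite{BJW,CRS}. These works leave open the conservative flow with noise when $s\ge d-2$ and $s>0$. We resolve that case in every dimension.

\subsection{Relative Entropy and Cluster Observables}

Let $\rho_N(t)$ be the law of $X_t=(X^1_t,\dots,X^N_t)$, and let $\mu_t=\frac1N\sum_i\delta_{X^i_t}$. We estimate the normalized relative entropy
\[
\cH(t)=\frac1N\int_{\R^{dN}}\rho_N(t)\log\frac{\rho_N(t)}{\brho_t^{\otimes N}} .
\]
A formal computation, as in Jabin--Wang \cite{JW}, gives
\begin{equation}\label{formal}
\cH'(t)\le-\frac12\,\E\iint_{x\ne y}K(x-y)\cdot\big(\nabla\log\brho(x)-\nabla\log\brho(y)\big)\ud(\mu-\brho)^{\otimes2}.
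\end{equation}
On the whole space, \eqref{formal} is useful only if the derivatives of $\log\brho$ are under control. For the planar log gas, Cai--Feng--Gong--Wang \cite{CFGW} obtained such control, with decay in time, by comparing derivatives of $\brho$ with $\brho$ itself through the maximum principle. We use the same idea. Since $x\cdot K(x)=0$, a Gaussian factor of $\brho$ drops out of \eqref{formal}, and we show that the remaining logarithmic derivatives are bounded and decay.

For $s>0$ there is a second difficulty. The integrand in \eqref{formal} has size $|x-y|^{-s}$ near the diagonal. It has no exponential moment, and for $s>2$ it is not controlled by the Fisher information either.

We remove this singularity instead of estimating it. The internal forces of a group of particles preserve its barycenter and its moment of inertia. We therefore replace a linear statistic $\sum_if(x_i)$ by an observable $\cA f$ which sees each tight cluster only through these two quantities. The forces between very close particles then contribute exactly zero to the evolution of $\cA f$.

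This construction requires clusters of bounded size. We show that larger clusters do not form by applying the same construction to a parabolic barrier, which yields an exponential supermartingale. The barrier argument needs a macroscopic density bound, and the relative entropy supplies it. One Gr\"onwall argument closes both estimates.

\subsection{Main Results}

We assume that $\brho_0$ is a smooth positive probability density and that, for some $\kappa>0$,
\begin{equation}\label{data}
\nabla^m\Big(\log\brho_0+\frac{|x|^2}{2\kappa}\Big)\in L^\infty(\R^d)\qquad\text{for all }m\ge1 .
\end{equation}
For example, the convolution of any compactly supported probability measure with an isotropic Gaussian satisfies \eqref{data}.

\begin{theorem}[Entropic Propagation of Chaos]\label{main}
Let $d\ge2$, $0<s<d$, $\sigma>0$, and let $J$ be antisymmetric. Assume \eqref{data} and $\rho_N(0)=\brho_0^{\otimes N}$. Then \eqref{particles} has a unique global strong solution without collisions, and \eqref{limit} has a unique solution $\brho\in C^\infty([0,\infty);\mathcal S(\R^d))$. For every
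\[
0<\theta<\min\Big\{1-\frac sd,\ \frac2s\Big\}
\]
there is $C=C(d,s,\sigma,J,\brho_0,\theta)$ such that, for all $N\ge2$,
\begin{equation}\label{rate}
\sup_{t\ge0}\cH(t)\le CN^{-\theta}.
\end{equation}
\end{theorem}

By the superadditivity of relative entropy and Pinsker's inequality, the $m$-particle marginals then satisfy
\[
\sup_{t\ge0}\|\rho_{N,m}(t)-\brho_t^{\otimes m}\|_{L^1}\le C\sqrt m\,N^{-\theta/2}.
\]

\begin{remark}
If $s\ge d-2$, the condition on $\theta$ is simply $\theta<1-s/d$. The limiting order $N^{s/d-1}$ is the sharp order of the modulated energy for noiseless and gradient flows \cite{CRS,HRS}. We do not claim that it is optimal for the relative entropy.
\end{remark}

\begin{remark}
Independence of the initial positions is used to exclude large microscopic clusters at time zero. Initial laws for which one only knows that $\cH(0)$ is small are not covered.
\end{remark}

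\subsection{Related Literature}

The \emph{modulated energy method} \cite{Ser20,NRS} treats gradient and conservative flows alike when $\sigma=0$. Noise produces the It\^o term $\Delta g$. For $s>d-2$ this term has the wrong sign and is not locally integrable. Rosenzweig--Serfaty \cite{RS23} carry the method through for $s<d-2$; see also \cite[Section 6.2.5]{Ser24}.

The \emph{modulated free energy method} of Bresch--Jabin--Wang \cite{BJW} cancels the It\^o term by using the dissipation of a gradient flow. Chodron de Courcel--Rosenzweig--Serfaty \cite{CRS} obtain in this way uniform-in-time convergence on the torus for $d-2\le s<d$. Recent refinements include \cite{CFGW,DGR,WZ}. A conservative flow has no such dissipation.

The \emph{relative entropy method} \cite{JW} applies to divergence-free kernels in $W^{-1,\infty}$, which corresponds to $s=0$. Whole-space versions appear in \cite{FW23,MRW,RS24}; the self-similar variables used below come from this line of work. The compactness proof of Fournier--Hauray--Mischler \cite{FHM} for the planar vortex model rests on the Fisher information. The duality method \cite{BDJ,DJ} rests on $L^2$ estimates, and $|x|^{-s}$ is locally square integrable only for $s<d/2$. Another approach that needs no potential structure is developed in \cite{NS}. To our knowledge, none of these gives the mean-field limit of \eqref{particles} for all $s<d$, even without a rate.

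Several further ingredients have precedents. Functions that ignore the internal coordinates of clusters go back to Graf's work on $N$-body scattering \cite{Graf}. Moments of inertia are used to study collisions in \cite{Tak,FT}. Our use of the entropy dissipation in Lemma \ref{evolution} follows the proof of entropic chaos in \cite{FHM}. Conditional laws and martingale decompositions appear in \cite{Lac,LLN}. Commutator estimates based on writing $g$ as a superposition of smooth kernels are proved in \cite{HRS}. A splitting into good and bad configurations is combined with logarithmic derivative estimates for the Landau equation in \cite{FW26}.

\subsection{Structure of the Article}

Section \ref{sec:apriori} contains the well-posedness statements and Section \ref{sec:log} the logarithmic estimates. The cluster observables are constructed in Section \ref{sec:cluster}. Section \ref{sec:nonconc} excludes microscopic concentration, and Section \ref{sec:proof} proves Theorem \ref{main}. Two elementary proofs are postponed to the Appendix.

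\section{\textit{A Priori} Estimates}\label{sec:apriori}

\subsection{Self-similar Variables}

Put $\Lambda(t)=(\kappa+2\sigma t)^{1/2}$. We replace $x$ by $x/\Lambda(t)$, $t$ by $\log(\Lambda(t)/\Lambda(0))$, and $J$ by $\sigma^{-1}\kappa^{-s/2}J$, keeping the same notation. Relative entropy is unchanged. With $\eps(t)=e^{-st}$, the generator of the particle system becomes
\[
\cL=\Delta-X\cdot\nabla+\eps\,b\cdot\nabla,\qquad b\cdot\nabla=\frac1N\sum_{i<j}K(x_i-x_j)\cdot(\nabla_i-\nabla_j),
\]
where $X=(x_1,\dots,x_N)$. The limit equation becomes
\begin{equation}\label{ss}
\mathcal P\brho=0,\qquad \mathcal P:=\partial_t+\eps u\cdot\nabla-\Delta-x\cdot\nabla-d .
\end{equation}
We work in these variables from now on. Let $\gamma$ be the standard Gaussian density and set
\[
w=\log(\brho/\gamma).
\]
Assumption \eqref{data} says that $\nabla^mw(0)$ is bounded for all $m\ge1$.

Fix a radial function $\zeta\in C_c^\infty(B(0,3);[0,1])$ equal to $1$ on $B(0,2)$, and put $g_n=g\,(1-\zeta(n\,\cdot))$. The smooth kernels $K_n=J\nabla g_n$ satisfy \eqref{structure} and $|K_n(x)|\le C|x|^{-s-1}$. Constants never depend on $N$ or $t$, and $A\lesssim B$ means $A\le CB$.

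\subsection{Global Well-posedness}

For a nonempty set $S\subset\{1,\dots,N\}$, define the barycenter and the moment of inertia
\[
x_S=\frac1{|S|}\sum_{i\in S}x_i,\qquad I_S=\sum_{i\in S}|x_i-x_S|^2 .
\]
The function $I_S$ is nondecreasing in $S$, and $\frac12\operatorname{diam}(S)^2\le I_S\le|S|\operatorname{diam}(S)^2$, where $\operatorname{diam}(S)=\max_{i,j\in S}|x_i-x_j|$. Moreover $\nabla_iI_S=2(x_i-x_S)$ for $i\in S$, and $\Delta I_S=2d(|S|-1)$.

\begin{proposition}\label{wp}
From any configuration of distinct points, the particle system has a unique global strong solution without collisions. It satisfies
\begin{equation}\label{second}
\ud|X_t|^2=2(dN-|X_t|^2)\ud t+2\sqrt2\,X_t\cdot\ud W_t .
\end{equation}
\end{proposition}

The proof is in the Appendix.

\begin{lemma}\label{regularity}
Equation \eqref{ss} has a solution $\brho\in C^\infty([0,\infty);\mathcal S(\R^d))$. Every such solution is a positive probability density and satisfies, for all $m\ge0$,
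\[
\sup_{t\ge0}\Big(\int|x|^2\brho+\|\brho\|_{W^{m,\infty}}+\|u\|_{W^{m,\infty}}+\|x\cdot u\|_{W^{m,\infty}}\Big)<\infty .
\]
\end{lemma}

\begin{proof}
The following estimates hold for the potential $g$, and for $g_n$ uniformly in large $n$.

Mass is conserved, and positivity follows from the strong maximum principle. By \eqref{structure} we have $\int(x\cdot u)\brho=0$, so $\frac{\ud}{\ud t}\int|x|^2\brho=2d-2\int|x|^2\brho$. In the original variables, $\brho$ solves a heat equation with a bounded divergence-free drift. The maximum principle and Nash's estimate \cite{Nash,CL} give $\|\brho_t\|_\infty\le\min\{\|\brho_0\|_\infty,C_d(\sigma t)^{-d/2}\}$, with $C_d$ independent of the drift. In the new variables, $\|\brho_t\|_\infty$ is therefore bounded.

Write $g=g'+g''$ with $g'=g\,\zeta(\cdot/a)$. Then $\|g'\|_1\lesssim a^{d-s}$, and $g''$ is bounded with all its derivatives. Put $U=g'*\brho$. The Gagliardo--Nirenberg--Moser product inequality gives
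\[
\|\nabla^m(\brho\nabla U)\|_2\lesssim\|\brho\|_\infty\|\nabla^{m+1}U\|_2+\|U\|_\infty\|\nabla^{m+1}\brho\|_2\lesssim a^{d-s}\|\nabla^{m+1}\brho\|_2 .
\]
All derivatives of $g''*\brho$ are bounded in terms of $a$ and the mass. Choosing $a$ small and then interpolating, we get
\[
\frac{\ud}{\ud t}\|\nabla^m\brho\|_2^2\le-\|\nabla^{m+1}\brho\|_2^2+C\|\brho\|_{H^m}^2\le-\|\nabla^m\brho\|_2^2+C\|\brho\|_2^2 .
\]
Thus every $H^m$ norm of $\brho$ is bounded uniformly in time. So is every $W^{m,\infty}$ norm of $\brho$ and of $u=Jg'*\nabla\brho+J\nabla g''*\brho$.

Interpolation on a unit ball and the second moment bound give
\[
|\nabla^m\brho(x)|\lesssim\|\brho\|_{L^1(B(x,1))}^{1/2}\|\brho\|_{W^{2m+d,\infty}}^{1/2}\lesssim(1+|x|)^{-1}.
\]
Hence $x\brho$ is bounded in $L^1\cap W^{m,\infty}$ for each $m$. By \eqref{structure}, $x\cdot u=\sum_{i,j}J_{ij}\,g*\partial_j(x_i\brho)$, and the same splitting of $g$ bounds this function in $W^{m,\infty}$.

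Finally, for the smooth bounded kernel $K_n$ a global solution exists. It solves a linear equation in which $u$ is bounded in every $W^{m,\infty}$ uniformly in $n$. Its Schwartz seminorms are therefore bounded on bounded time intervals, uniformly in $n$. A subsequence converges to the required solution.
\end{proof}

We fix any such solution. Its uniqueness will follow from \eqref{rate}.

\section{Logarithmic Derivative Estimates}\label{sec:log}

\begin{theorem}[Logarithmic Derivative Estimate]\label{logest}
Let $c=\frac12\min\{s,1\}$. For all $t\ge0$ and $m\ge1$,
\[
|\nabla^mw(t,x)|\le C_me^{-ct},\qquad |w(t,x)|+|\nabla^2\partial_tw(t,x)|\le Ce^{-ct}(1+|x|).
\]
\end{theorem}

\begin{proof}
The ratio $h=\brho/\gamma$ solves
\[
\gamma^{-1}\mathcal P(\gamma h)=\partial_th+(\eps u+x)\cdot\nabla h-\Delta h-\eps(x\cdot u)h=0 .
\]
For a multi-index $\mathbf n$, set $\Theta_{\mathbf n}=\gamma\,\partial^{\mathbf n}h$. This is a Schwartz function, since it is obtained from $\brho$ by a differential operator with polynomial coefficients. Differentiating the equation gives
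\[
\mathcal P\Theta_{\mathbf n}=-|\mathbf n|\Theta_{\mathbf n}+\eps\sum_{|\mathbf n'|\le|\mathbf n|}c_{\mathbf n\mathbf n'}\Theta_{\mathbf n'} .
\]
The coefficients $c_{\mathbf n\mathbf n'}$ are combinations of derivatives of $u$ and $x\cdot u$, so they are bounded by Lemma \ref{regularity}. Let $\Theta=(\Theta_{\mathbf n})_{1\le|\mathbf n|\le m}$ and note that $\Theta_0=\brho$. Where $\Theta\neq0$, convexity of the Euclidean norm yields
\[
\mathcal P|\Theta|\le(C\eps-1)|\Theta|+C\eps\brho .
\]

We compare $|\Theta|$ with a multiple of $\brho$. Let $A$ solve $A'=(C\eps-1)A+C\eps$, with $A(0)>0$ so large that $|\Theta|\le A\brho$ at time zero. This is possible by \eqref{data}. The function $F=|\Theta|-A\brho$ tends to zero at infinity, uniformly on bounded time intervals. Where $F>0$, it is smooth and satisfies $\mathcal PF\le(C\eps-1)F$. The maximum principle gives $F\le0$.

Since $\eps=e^{-st}$, we have $A(t)\lesssim e^{-ct}$. Thus $|\partial^{\mathbf n}h|\lesssim e^{-ct}h$ for $1\le|\mathbf n|\le m$. The derivatives of $w=\log h$ are polynomials without constant term in the ratios $\partial^{\mathbf n}h/h$, which proves the first bound.

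From $\int e^w\gamma=1$ and $|w(t,x)-w(t,0)|\lesssim e^{-ct}|x|$ we obtain $|w(t,0)|\lesssim e^{-ct}$. The bound on $\nabla^2\partial_tw$ follows from the equation
\begin{equation}\label{weq}
\partial_tw=\Delta w+|\nabla w|^2-x\cdot\nabla w-\eps\,(u\cdot\nabla w-x\cdot u)
\end{equation}
and Lemma \ref{regularity}.
\end{proof}

\section{Cluster Observables}\label{sec:cluster}

\subsection{Scales and Good Configurations}

Given $\theta$ as in Theorem \ref{main}, choose $s<\beta<\alpha<d$ such that
\[
\theta\le\min\{1-s/\alpha,\ d/\beta-1,\ 2/\beta\}.
\]
This is possible with $\alpha$ close to $d$ and $\beta$ close to $s$, because $d/s-1>1-s/d$. Set
\[
\ell_0=N^{-1/\alpha},\qquad r=N^{-1/\beta},\qquad\delta=\min\{1,(\alpha-s)/2\}.
\]
Then $r/\ell_0\to0$ and $r^{-s}/N\to0$ as $N\to\infty$, and
\begin{equation}\label{scales}
\ell_0^{d-s}\le\ell_0^{-s}/N\le N^{-\theta},\qquad Nr^d\le N^{-\theta},\qquad r^2\le N^{-\theta}.
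\end{equation}

An integer $k\ge2$ and a number $L\ge1$, both independent of $N$, will be chosen in Section \ref{sec:nonconc}. We write $C_k$ for constants that may depend on $k$ but not on $L$. We write $o(1)$ for quantities that tend to zero as $N\to\infty$ with $k,L$ fixed, uniformly in all other variables. Throughout, $N$ is large.

Let $\cG$ be the closed set of configurations whose empirical measure satisfies
\begin{equation}\label{good}
\mu(B(x,\ell))\le k\ell^\alpha\qquad\text{for all open balls of radius }\ell\ge\ell_0 .
\end{equation}
On $\cG$, an open ball of radius $\ell_0$ contains at most $k$ particles. Furthermore, for all $x\in\R^d$ and $\lambda>0$,
\begin{equation}\label{morrey}
\frac1N\sum_{j:\,|x-x_j|>r}|x-x_j|^{-s}\min\Big\{1,\frac\lambda{|x-x_j|}\Big\}\le C_k\Big(\frac{r^{-s}}N+\lambda^\delta\Big).
\end{equation}
Indeed, the particles in $B(x,\ell_0)$ contribute at most $kr^{-s}/N$. For the others, use $\min\{1,a\}\le a^\delta$ and sum \eqref{good} over dyadic shells, noting that $s+\delta<\alpha$.

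\subsection{Construction and Invariance}

Define
\[
r_2=r,\qquad r_{m+1}=3\sqrt k\,e^{L/2}r_m,\qquad r_*=\sqrt2\,e^{L/2}r_k .
\]
The ratio $r_*/r$ is independent of $N$, so we may assume $4r_*\le\ell_0$. Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For nonempty $S$, put
\[
\chi_S=\begin{cases}1,&|S|=1,\\ \vartheta\big(L^{-1}\log(I_S/r_{|S|}^2)\big),&2\le|S|\le k,\\ 0,&|S|>k,\end{cases}
\qquad\pi_S=\chi_S\prod_{S'\supsetneq S}(1-\chi_{S'}).
\]
These are smooth functions of $X$. For a smooth function $f$ on $\R^d$, define
\[
f_S=|S|f(x_S)+\frac{I_S}{2d}\Delta f(x_S),\qquad\cA f=\sum_S\pi_Sf_S,
\]
and
\[
e_S(f)=f_S-\sum_{i\in S}f(x_i),\qquad R_f=\sum_{|S|\ge2}\pi_S\,e_S(f).
\]

Call $S$ \emph{active} at $X$ if $|S|=1$, or if $2\le|S|\le k$ and $I_S\le e^Lr_{|S|}^2$. An active set has diameter at most $r_*$. If $S$ is not active at $X$, then $\chi_S$ vanishes near $X$.

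\begin{lemma}[Invariance]\label{invariance}
In a neighborhood of $\cG$ we have $\cA f=\sum_if(x_i)+R_f$. If $X\in\cG$ and $0<|x_i-x_j|\le r$, then
\[
K(x_i-x_j)\cdot(\nabla_i-\nabla_j)\cA f(X)=0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal U\supset\cG$ be the open set on which any $k+1$ particles have diameter greater than $\ell_0/2$. We claim:
\begin{quote}
$(*)$ If $S,S'$ are active at $X\in\mathcal U$, intersect, and neither contains the other, then $\chi_{S\cup S'}=1$ near $X$.
\end{quote}
Let $m=\max\{|S|,|S'|\}$, so that $2\le m<|S\cup S'|$. The union has diameter at most $2\sqrt2e^{L/2}r_m\le\ell_0/2$, hence at most $k$ elements. Therefore $I_{S\cup S'}\le8ke^Lr_m^2<r_{m+1}^2\le r_{|S\cup S'|}^2$, which proves $(*)$.

Fix $X\in\mathcal U$ and mark each set $S$ independently with probability $\chi_S(X)$. All singletons are marked. By $(*)$, the union of two intersecting marked sets is almost surely marked. The maximal marked sets therefore form a partition of $\{1,\dots,N\}$. Since $\pi_S(X)$ is the probability that $S$ is a maximal marked set, we get $\sum_{S\ni i}\pi_S=1$ for each $i$. This proves the first statement.

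Now let $P=\{i,j\}$ with $|x_i-x_j|\le r$. Then $I_P<r_2^2$, so $\chi_P=1$ near $X$. Say that $S$ \emph{splits} $P$ if it contains exactly one of $i,j$. If $S$ is active and splits $P$, then $\chi_{S\cup P}=1$ near $X$. This follows from $(*)$, or from $\chi_P=1$ when $S$ is a singleton. There are two consequences near $X$.

First, $\pi_S=0$ whenever $S$ splits $P$. Indeed, either $\chi_S=0$ or the factor $1-\chi_{S\cup P}$ vanishes.

Second, if $S$ does not split $P$, every factor $1-\chi_{S'}$ in $\pi_S$ for which $S'$ splits $P$ may be deleted. If $S'$ is not active, this factor equals $1$. If $S'$ is active, the product contains the vanishing factor $1-\chi_{S'\cup P}$, which is not deleted.

So, near $X$, the observable $\cA f$ is a smooth function of those $x_S$ and $I_S$ for which $S$ does not split $P$. For such $S$ we have $(\nabla_i-\nabla_j)x_S=0$, while $(\nabla_i-\nabla_j)I_S$ equals $0$ or $2(x_i-x_j)$. We conclude by \eqref{structure}.
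\end{proof}

Let $\cN=\cN(X)$ be the set of indices $i$ such that $|x_i-x_j|\le r_*$ for some $j\ne i$.

\begin{lemma}[Size of the Correction]\label{size}
Let $X\in\cG$ consist of distinct points and let $\lambda\ge r_*$. Suppose that $|\nabla^mf|\le a_i\lambda^{2-m}$ on $B(x_i,r_*)$ for $m=2,3,4$ and all $i$. Put $\mathsf a=\sum_{i\in\cN}a_i$. Then
\begin{align}
|R_f|+|X\cdot\nabla R_f-R_{x\cdot\nabla f}|&\le C_kr_*^2\,\mathsf a,\label{R0}\\
|\nabla_iR_f|&\le C_kr_*a_i\one_{i\in\cN},\label{R1}\\
|\Delta R_f|&\le C_k\big(L^{-1}+r_*^2\lambda^{-2}\big)\mathsf a .\label{R2}
\end{align}
The bound \eqref{R0} uses only the hypothesis for $m=2$.
\end{lemma}

The proof is in the Appendix. The small factor in \eqref{R2} is the reason for the term $I_S\Delta f/(2d)$ in $f_S$ and for the logarithmic cutoff in $\chi_S$.

Introduce the symmetric kernel
\[
\varphi_f(x,y)=K(x-y)\cdot(\nabla f(x)-\nabla f(y)).
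\]
By Lemma \ref{invariance}, only pairs at distance greater than $r$ contribute to $b\cdot\nabla\cA f$. The part of their contribution that involves $R_f$ is
\[
\sum_i\nabla_iR_f\cdot\frac1N\sum_{j:\,|x_i-x_j|>r}K(x_i-x_j).
\]
By \eqref{R1}, and \eqref{morrey} with $\lambda=r$, this is at most $C_k(r_*/r)(r^{-s}/N+r^\delta)\mathsf a$ in absolute value. Hence, under the hypotheses of Lemma \ref{size},
\begin{equation}\label{drift}
\Big|b\cdot\nabla\cA f-\frac1N\sum_{i<j,\ |x_i-x_j|>r}\varphi_f(x_i,x_j)\Big|\le o(1)\,\mathsf a .
\end{equation}

\section{Non-concentration Estimate}\label{sec:nonconc}

\subsection{Stopping Times}

Write $\nu_t=\mu_t-\brho_t$ and $C_1=1+\sup_t\E|X_t|^2/N$. By \eqref{second}, $C_1$ is finite and independent of $N$.

Let $\ell_1\in(0,\frac12)$ be a third parameter, independent of $N$. Choose a finite $\ell_1$-net of the closed ball of radius $\ell_1+(C_1\ell_1^{-d})^{1/2}$ centered at the origin. Let $\mathcal F$ be the family of functions $\zeta((\cdot-y)/\ell_1)$ with $y$ in this net. Define
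\begin{gather*}
\tau_1=\inf\{t:X_t\notin\cG\},\qquad\tau_2=\inf\Big\{t:\max_{f\in\mathcal F}|\langle f,\nu_t\rangle|\ge\ell_1^d\Big\},\\
\tau_3=\inf\{t:|X_t|^2\ge C_1N\},\qquad\tau=\tau_1\wedge\tau_2\wedge\tau_3 .
\end{gather*}
On $\{\tau>0\}$ we have $X_t\in\cG$ for all $t\le\tau$.

Let $t<\tau_2\wedge\tau_3$. A ball of radius $\ell_1$ either lies in a set $\{f=1\}$ with $f\in\mathcal F$, or lies in $\{|x|^2\ge C_1\ell_1^{-d}\}$. In both cases its $\mu_t$-mass is at most $C\ell_1^d$, by Lemma \ref{regularity} or by Chebyshev's inequality. Covering larger balls, we obtain a constant $C_2$, independent of $k,L,\ell_1$, such that
\begin{equation}\label{macro}
\mu_t(\overline B(x,\ell))\le C_2\ell^d\qquad\text{for all }x\in\R^d,\ \ell\ge\ell_1/4,\ t<\tau_2\wedge\tau_3 .
\end{equation}

The time $\tau_3$ is easy to estimate. By \eqref{second}, the process $Y=(|X|^2-\E|X|^2)/N$ solves $\ud Y=-2Y\ud t+\ud M$, where $M$ is a martingale with $\E\langle M\rangle_t\lesssim t/N$. Also $\E Y_0^2\lesssim1/N$, and $Y_{\tau_3}\ge1$ when $\tau_3<\infty$. It\^o's formula for $Y^2$ gives
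\begin{equation}\label{tau3}
\PP(\tau_3\le t)\le\E Y_{t\wedge\tau_3}^2\lesssim(1+t)/N .
\end{equation}

\subsection{A Barrier for the Particle System}

\begin{proposition}[Non-concentration]\label{nonconc}
The parameters $k,L,\ell_1$ can be chosen so that, for all large $N$ and all $t\ge0$,
\[
\PP(\tau_1\le t,\ \tau_1<\tau_2\wedge\tau_3)\le C(1+t)/N .
\]
\end{proposition}

\begin{proof}
We choose $k$ first (in Step 4, in terms of $d,\alpha,C_2$ only), then $L$, and then $\ell_1$.

\emph{Step 1: the barrier.} Put $\alpha'=(\alpha+d)/2$ and $c_0=(d-\alpha')/4$. Fix $q>d$ with $(d+2)^2/(8q)\le c_0$, and let
\[
\Phi(y)=\Big(1+\frac{|y|^2}{2q}\Big)^{-q/2}.
\]
With $\eta=|y|^2/(2q+|y|^2)$, we have $y\cdot\nabla\Phi=-q\eta\Phi$ and
\begin{equation}\label{profile}
\frac{\alpha'}2+\frac{y\cdot\nabla\Phi}{2\Phi}+\frac{\Delta\Phi}\Phi=\frac{\alpha'-d}2+\frac d2\eta+\eta(1-\eta)-\frac q2\eta^2\le-2c_0+\frac{(d+2)^2}{8q}\le-c_0 .
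\end{equation}
Fix $\ell\in[\ell_0,\ell_1]$, $t_0\ge0$ and $x_0\in\R^d$, and let $t_1=\max\{t_0-\ell_1^2,0\}$. For $t_1\le t\le t_0$, define
\[
\lambda=(\ell^2+t_0-t)^{1/2},\qquad F=\ell^\alpha\lambda^{-\alpha'}\Phi\Big(\frac{x-e^{t_0-t}x_0}\lambda\Big),\qquad f=\log(1+F),\qquad\omega=\frac F{1+F}.
\]
Note that $\ell_0\le\lambda\le\sqrt2\ell_1$. Write $\mathcal D=\partial_t-x\cdot\nabla$. The argument $y$ of $\Phi$ satisfies $\mathcal Dy=(\frac1{2\lambda^2}-1)y$. So \eqref{profile} gives $(\mathcal D+\Delta)F\le(q-c_0\lambda^{-2})F$, that is,
\begin{equation}\label{super}
\mathcal Df+\Delta f+|\nabla f|^2\le(q-c_0\lambda^{-2})\,\omega .
\end{equation}
Each derivative of $\Phi$ and of $y\cdot\nabla\Phi$ is bounded by a multiple of $\Phi$. Hence
\begin{equation}\label{symbol}
|\nabla^mf|\lesssim\omega\lambda^{-m}\ \ (1\le m\le4),\qquad|\nabla^2\mathcal Df|\lesssim\omega\lambda^{-4},\qquad|\nabla\log\omega|\lesssim\lambda^{-1},
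\end{equation}
with constants depending only on $d$ and $\alpha$. In particular, $\omega$ varies by a bounded factor on balls of radius $\lambda$.

\emph{Step 2: a supermartingale.} Let $Z=\exp(\cA f)$ and $\Omega=\sum_i\omega(x_i)$. Consider $X\in\cG$ with distinct points. Lemma \ref{size} applies with $a_i=C\omega(x_i)\lambda^{-2}$, and $r_*/\lambda=o(1)$. We have
\begin{align*}
\frac{(\partial_t+\cL)Z}Z={}&\sum_i(\mathcal Df+\Delta f+|\nabla f|^2)(x_i)+(\partial_t-X\cdot\nabla)R_f+\Delta R_f\\
&+2\sum_i\nabla f(x_i)\cdot\nabla_iR_f+|\nabla R_f|^2+\eps\,b\cdot\nabla\cA f .
\end{align*}
Apply \eqref{R0} to both $f$ and $\mathcal Df$. This gives $|(\partial_t-X\cdot\nabla)R_f|\le o(1)\lambda^{-2}\Omega$. By \eqref{R1}, the two terms containing $\nabla R_f$ in the second line obey the same bound. By \eqref{R2}, $|\Delta R_f|\le(C_k/L+o(1))\lambda^{-2}\Omega$.

For the drift, \eqref{symbol} yields
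\[
|\varphi_f(x,y)|\lesssim\lambda^{-2}(\omega(x)+\omega(y))\,|x-y|^{-s}\min\{1,\lambda/|x-y|\}.
\]
Thus \eqref{drift} and \eqref{morrey} give $|b\cdot\nabla\cA f|\le(C_k\lambda^\delta+o(1))\lambda^{-2}\Omega$. Together with \eqref{super},
\[
\frac{(\partial_t+\cL)Z}Z\le\big(-c_0+C_kL^{-1}+C_k\ell_1^\delta+o(1)\big)\lambda^{-2}\Omega\le0,
\]
provided $L$ is large, $\ell_1$ is small and $N$ is large. On $\{\tau>t_1\}$, the process $Z(t\wedge\tau,X_{t\wedge\tau})$ is therefore a nonnegative local supermartingale for $t\in[t_1,t_0]$.

\emph{Step 3: comparison with products.} For large $N$, \eqref{R0} gives $|R_f|\le\Omega/2$ on $\cG$. Since $\omega\le f$ and $(1+F)e^{\omega/2}\le1+2F$,
\[
Z^-:=\prod_i(1+F(t,x_i))^{1/2}\le Z\le\prod_i(1+2F(t,x_i))=:Z^+\qquad\text{on }\cG .
\]
We bound $Z^+$ at time $t_1$. If $0<t_1<\tau$, then $\lambda\ge\ell_1$ at that time. By \eqref{macro} and $q>d$, we get $\langle F,\mu_{t_1}\rangle\lesssim\ell^\alpha\lambda^{d-\alpha'}\le\ell^\alpha$, and so $Z^+\le e^{C_3N\ell^\alpha}$. If $t_1=0$, independence and $\brho_0\in L^\infty$ give
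\[
\E Z^+(0,X_0)\le e^{2N\langle F(0),\brho_0\rangle}\le e^{C_3N\ell^\alpha}.
\]
The constant $C_3$ does not depend on $k,L,\ell_1$. By Step 2 and Fatou's lemma,
\begin{equation}\label{expbound}
\E\big[\one_{t_1<\tau\le t_0}Z^-(\tau,X_\tau)\big]\le e^{C_3N\ell^\alpha}.
\end{equation}
When $t_0=0$, we also have $\E Z^-(0,X_0)\le e^{C_3N\ell^\alpha}$, simply because $Z^-\le Z^+$.

\emph{Step 4: union bound.} Suppose that $\tau_1\le t$ and $\tau_1<\tau_2\wedge\tau_3$, so that $\tau=\tau_1$. Condition \eqref{good} fails along a sequence of times converging to $\tau$, and it cannot fail for radii at least $1$. By compactness, there is a closed ball $\overline B(x,\ell')$ with $\ell_0\le\ell'\le1$ containing at least $kN(\ell')^\alpha$ particles at time $\tau$. If $k>C_2$, then \eqref{macro} forces $\ell'<\ell_1/4$. Also $|x|\le(C_1N)^{1/2}+1$.

Choose $\ell\in\ell_02^{\mathbb N_0}$ with $\ell'\le\ell<2\ell'$. Then choose $t_0\in\ell^2\mathbb N_0$ with $\tau\le t_0<\tau+\ell^2$. Finally choose $x_0\in\ell\mathbb Z^d$ with $|x-e^{t_0-\tau}x_0|\le2\sqrt d\,\ell$. For large $N$ we have $|x_0|\le N$, so the number of possible triples $(\ell,t_0,x_0)$ is at most
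\[
C(1+t)N^{d+1+(d+2)/\alpha}.
\]
Either $t_1<\tau\le t_0$, or $\tau=t_0=0$.

At time $\tau$ we have $\ell\le\lambda\le\sqrt2\ell$. Hence on $\overline B(x,\ell')$,
\[
F\ge C^{-1}\ell^{\alpha-\alpha'}\ge\ell^{(\alpha-\alpha')/2},
\]
if $\ell_1$ is small. With $c_1=2^{-\alpha-2}(\alpha'-\alpha)$, it follows that
\[
\log Z^-(\tau,X_\tau)\ge c_1kN\ell^\alpha\log(1/\ell).
\]
Decrease $\ell_1$ so that $2C_3\le c_1k\log(1/\ell_1)$ and $\ell^\alpha\log(1/\ell)$ is increasing on $(0,\ell_1)$. By Step 3 and Markov's inequality, each fixed triple accounts for a probability of at most
\[
\exp\big(-\tfrac12c_1kN\ell^\alpha\log(1/\ell)\big)\le N^{-c_1k/(2\alpha)} .
\]
It suffices to take $k>C_2$ with $c_1k/(2\alpha)\ge d+2+(d+2)/\alpha$.
\end{proof}

The parameters $k,L,\ell_1$ are now fixed, and constants may depend on them.

\section{Proof of Main Result}\label{sec:proof}

Let $\|f\|_*=\max_{1\le m\le4}\|\nabla^mf\|_\infty$ and
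\[
\bar\varphi_f(t,x)=\int\varphi_f(x,y)\brho(t,y)\ud y .
\]
Since $|\varphi_f(x,y)|\lesssim\|f\|_*|x-y|^{-s}$, we have $\|\bar\varphi_f\|_\infty\lesssim\|f\|_*$. Symmetrization and \eqref{structure} give
\begin{equation}\label{identities}
\langle u\cdot\nabla f,\brho\rangle=\tfrac12\langle\bar\varphi_f,\brho\rangle,\qquad\bar\varphi_w=u\cdot\nabla\log\brho=u\cdot\nabla w-x\cdot u,\qquad\langle\bar\varphi_w,\brho\rangle=0 .
\end{equation}
For the second identity, $x\cdot K(x)=0$ allows us to replace $w$ by $\log\brho$ in $\varphi_w$, and $\operatorname{div}K=0$ removes the term $\int K(x-y)\cdot\nabla\brho(y)\ud y$. These computations are made with $K_n$ and passed to the limit by dominated convergence.

\subsection{Time Evolution of Relative Entropy}

By \eqref{weq} and \eqref{identities},
\[
\psi:=\partial_tw+\Delta w-x\cdot\nabla w+\eps\bar\varphi_w=2\Delta w-2x\cdot\nabla w+|\nabla w|^2 .
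\]
Theorem \ref{logest} gives $|\psi|\lesssim e^{-ct}(1+|x|)$. Define
\[
V_t=\langle w(t),\mu_t\rangle-\langle w(0),\mu_0\rangle-\int_0^t\langle\psi(t'),\mu_{t'}\rangle\ud t' .
\]

\begin{lemma}[Entropy Inequality]\label{evolution}
For all $t\ge0$, we have $\cH(t)\le-\E V_t\le C$.
\end{lemma}

\begin{proof}
Let $\rho^n$ be the law of the system with kernel $K_n$, and put $\Gamma=\gamma^{\otimes N}$. Write $H(\cdot|\cdot)$ for the unnormalized relative entropy. By \eqref{structure}, $\Gamma$ is invariant for this smooth system, and the classical dissipation identity reads
\[
\frac{\ud}{\ud t}H(\rho^n|\Gamma)=-\int\rho^n\Big|\nabla\log\frac{\rho^n}\Gamma\Big|^2 .
\]
Use $-|a|^2\le-2a\cdot a'+|a'|^2$ with $a'=(\nabla w(x_i))_i$, and integrate by parts. The right-hand side is then at most $\int\rho^n\sum_i\psi(x_i)$. Therefore
\[
H(\rho^n(t)|\Gamma)\le N\langle w(0),\brho_0\rangle+\int_0^t\int\rho^n\sum_i\psi(t',x_i)\ud t' .
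\]
The regularized process agrees with $X$ until two particles come within distance $3/n$. By Proposition \ref{wp}, it converges to $X$ almost surely, and its second moments do not depend on $n$. By lower semicontinuity of the entropy, the last inequality holds for $\rho_N$.

Since $N\cH(t)=H(\rho_N(t)|\Gamma)-N\E\langle w(t),\mu_t\rangle$, we obtain $\cH(t)\le-\E V_t$. The upper bound follows from Theorem \ref{logest} and $\E|X_t|^2\le C_1N$.
\end{proof}

\subsection{Estimates from Conditional Laws}

In this subsection and the next, the time $t$ is fixed and $X$ has law $\rho_N(t)$. The following lemma plays the role of the large deviation theorem of \cite{JW}. Let $G_v(z)=(4\pi v)^{-d/2}e^{-|z|^2/(4v)}$.

\begin{lemma}\label{conditional}
\begin{itemize}
\item[(a)] For bounded $f$, $\ \E\langle f,\nu\rangle^2\lesssim\|f\|_\infty^2(\cH+1/N)$.
\item[(b)] Let $n_\ell$ be the number of indices $j$ such that $|x_i-x_j|\le\ell$ for some $i<j$. Then $\E n_\ell\lesssim N(\cH+N\ell^d)$.
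\item[(c)] Let $v\ge\ell_0^2$, and let $T$ be a deterministic kernel with $|T(\xi,x)|\le G_v(\xi-x)$. Put $T\nu(\xi)=\int T(\xi,x)\nu(\mathrm dx)$. Then
\[
\E\big[\one_\cG\|T\nu\|_2^2\big]\lesssim\frac{v^{-d/2}}N+\min\{v^{(\alpha-d)/2},v^{-d/2}\}\,\cH .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $p_j$ be the conditional density of $x_j$ given $x_1,\dots,x_{j-1}$. Put $\bar p=\frac1N\sum_jp_j$ and $h=\sqrt{\bar p}-\sqrt{\brho}$. The chain rule for entropy says that $\sum_j\E H(p_j|\brho)=N\cH$. Using the inequality $\|\sqrt p-\sqrt{\brho}\|_2^2\le H(p|\brho)$ and the convexity of entropy, we get
\begin{equation}\label{hell}
\sum_j\E\|\sqrt{p_j}-\sqrt{\brho}\|_2^2\le N\cH,\qquad\E\|h\|_2^2\le\cH .
\end{equation}
The variables $f(x_j)-\langle f,p_j\rangle$ are martingale differences, so
\begin{equation}\label{mart}
\E\langle f,\mu-\bar p\rangle^2\le N^{-1}\E\langle f^2,\mu\rangle .
\end{equation}

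Part (a) follows from these bounds and $\|\bar p-\brho\|_1\le2\|h\|_2$.

For (b), let $E_j=\bigcup_{i<j}\overline B(x_i,\ell)$. Then $p_j(E_j)\le2\brho(E_j)+2\|\sqrt{p_j}-\sqrt{\brho}\|_2^2$ and $\brho(E_j)\lesssim N\ell^d$. Sum over $j$ and use \eqref{hell}.

For (c), put $M=C\min\{v^{(\alpha-d)/2},v^{-d/2}\}$. If $C$ is large, then $G_v*\brho\le M$, and $G_v*\mu\le M$ on $\cG$ by \eqref{good}. Hence, on $\cG$,
\[
|T\nu|\le|T(\mu-\bar p)|+\min\{|T(\bar p-\brho)|,2M\}.
\]
By \eqref{mart}, $\E\|T(\mu-\bar p)\|_2^2\le\|G_v\|_2^2/N\lesssim v^{-d/2}/N$. Next, $\bar p-\brho=h^2+2h\sqrt{\brho}$, so the Cauchy--Schwarz inequality gives
\[
|T(\bar p-\brho)|\le G_v*h^2+2(M\,G_v*h^2)^{1/2}.
\]
It follows that $\min\{|T(\bar p-\brho)|,2M\}\le4(M\,G_v*h^2)^{1/2}$. The squared $L^2$ norm of the right-hand side is $16M\|h\|_2^2$, and we conclude by \eqref{hell}.
\end{proof}

\subsection{Consistency of the Cluster Observables}

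\begin{proposition}[Consistency]\label{consistency}
Let $f$ be smooth with $\|f\|_*<\infty$. Define $\mathcal E_f$ on $\cG$ by
\[
\frac1N\cL\cA f=\langle\Delta f-x\cdot\nabla f+\eps\bar\varphi_f,\mu\rangle-\frac\eps2\langle\bar\varphi_f,\brho\rangle+\mathcal E_f .
\]
Then $\E[\one_\cG|\mathcal E_f|]\le C\|f\|_*(\cH+N^{-\theta})$.
\end{proposition}

\begin{proof}
By linearity we may assume $\|f\|_*=1$. Call a random variable \emph{admissible} if the expectation of its absolute value on $\cG$ is at most $C(\cH+N^{-\theta})$.

\emph{Step 1: the correction.} Apply Lemma \ref{size} with $\lambda=a_i=1$. Since $|\nabla^2(x\cdot\nabla f)|\lesssim1+|x|$, we obtain
\[
|\Delta R_f|+|X\cdot\nabla R_f|\lesssim|\cN|+r^2(N+|X|^2).
\]
The error in \eqref{drift} is also at most $C|\cN|$. On $\cG$ we have $|\cN|\le2kn_{r_*}$. By Lemma \ref{conditional}(b) and \eqref{scales}, all these terms are admissible after division by $N$. It remains to prove that
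\begin{equation}\label{remaining}
\frac1{N^2}\sum_{i<j,\ |x_i-x_j|>r}\varphi_f(x_i,x_j)-\langle\bar\varphi_f,\mu\rangle+\frac12\langle\bar\varphi_f,\brho\rangle
\end{equation}
is admissible.

\emph{Step 2: smoothing at the scale $\ell_0$.} We have $g=c_{d,s}\int_0^\infty v^{(d-s)/2-1}G_v\ud v$. Let $g^\flat$ be the same integral restricted to $v\ge\ell_0^2$. Define $\varphi^\flat$ and $\bar\varphi^\flat$ as $\varphi_f$ and $\bar\varphi_f$, with $g^\flat$ in place of $g$. Writing $z=x-y$, direct integration gives
\[
|\varphi^\flat|\lesssim|z|^2\ell_0^{-s-2},\qquad|\varphi_f-\varphi^\flat|\lesssim|z|^{-s}e^{-|z|^2/(8\ell_0^2)} .
\]
Consequently $\|\bar\varphi_f-\bar\varphi^\flat\|_\infty\lesssim\ell_0^{d-s}$, and
\[
|\varphi_f\one_{|z|>r}-\varphi^\flat|\lesssim|z|^{-s}\one_{r<|z|<\ell_0}+\ell_0^{-s}e^{-|z|^2/(8\ell_0^2)} .
\]
Sum this inequality over pairs and divide by $N^2$. By \eqref{good}, the last term contributes at most $C\ell_0^{-s}/N$.

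On $\cG$, there are at most $kn_\ell$ pairs whose distance is both at most $\ell$ and less than $\ell_0$. Let $\ell$ run over $r2^{\mathbb N_0}\cap[r,2\ell_0]$. By Lemma \ref{conditional}(b), the expected contribution of the first term is at most
\[
\frac C{N^2}\sum_\ell\ell^{-s}\,\E n_\ell\lesssim\frac{r^{-s}}N\cH+\ell_0^{d-s}.
\]
By \eqref{scales}, these errors are admissible. Since $\varphi^\flat$ vanishes on the diagonal, \eqref{remaining} equals $\frac12\langle\varphi^\flat,\nu\otimes\nu\rangle$ up to admissible terms.

\emph{Step 3: the commutator.} The field $\mathbf v=J^{\mathsf T}\nabla f$ is bounded, Lipschitz and divergence-free. We have
\[
\langle\varphi^\flat,\nu\otimes\nu\rangle=c_{d,s}\int_{\ell_0^2}^\infty v^{(d-s)/2-1}B_v\ud v,\qquad B_v=2\iint\nabla G_v(x-y)\cdot\mathbf v(x)\,\nu(\mathrm dx)\nu(\mathrm dy).
\]
Put $T_v(\xi,x)=\nabla G_{v/2}(x-\xi)\cdot(\mathbf v(x)-\mathbf v(\xi))$. The identity $G_v=G_{v/2}*G_{v/2}$ gives
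\[
B_v=2\int(T_v\nu)(G_{v/2}*\nu)\ud\xi-\int\mathbf v\cdot\nabla\big[(G_{v/2}*\nu)^2\big]\ud\xi .
\]
The second integral vanishes. Both $|T_v(\xi,x)|$ and $G_{v/2}(\xi-x)$ are bounded by $CG_v(\xi-x)$. The Cauchy--Schwarz inequality and Lemma \ref{conditional}(c) therefore yield
\[
\E\big[\one_\cG|\langle\varphi^\flat,\nu\otimes\nu\rangle|\big]\lesssim\frac1N\int_{\ell_0^2}^\infty v^{-s/2-1}\ud v+\cH\int_0^\infty\min\{v^{(\alpha-s)/2},v^{-s/2}\}\frac{\ud v}v\lesssim\frac{\ell_0^{-s}}N+\cH .
\]
The last integral converges because $0<s<\alpha$.
\end{proof}

\subsection{Control of Relative Entropy}

We first estimate the probability that the process has been stopped.

\begin{lemma}\label{exit}
For large $N$ and all $t\ge0$,
\[
\PP(\tau\le t)\lesssim(1+t)^2N^{-\theta}+(1+t)\int_0^t\cH(t')\ud t' .
\]
\end{lemma}

\begin{proof}
Chebyshev's inequality gives $\PP(\tau_2=0)\lesssim1/N$. By \eqref{tau3} and Proposition \ref{nonconc}, it remains to consider the event $\{0<\tau=\tau_2\le t\}$.

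Let $f\in\mathcal F$. By \eqref{ss} and \eqref{identities},
\[
\frac{\ud}{\ud t}\langle f,\brho\rangle=\langle\Delta f-x\cdot\nabla f,\brho\rangle+\frac\eps2\langle\bar\varphi_f,\brho\rangle .
\]
Apply It\^o's formula to $\cA f/N$ and subtract this identity. By \eqref{R0}, on $\{\tau>0\}$,
\[
\langle f,\nu_{t\wedge\tau}\rangle=O(r^2)+\langle f,\nu_0\rangle+\int_0^{t\wedge\tau}\langle\Delta f-x\cdot\nabla f+\eps\bar\varphi_f,\nu\rangle\ud t'+\int_0^{t\wedge\tau}\mathcal E_f\ud t'+M_t .
\]
Here $M$ is a martingale with $\E M_t^2\lesssim t/N$, by \eqref{R1}.

On the event under consideration, the left-hand side has modulus at least $\ell_1^d$ for some $f\in\mathcal F$. For large $N$, one of the last four terms must then exceed $\ell_1^d/5$ in modulus. The terms $\langle f,\nu_0\rangle$ and $M_t$ have second moments at most $C(1+t)/N$. Since $f$ has compact support, Lemma \ref{conditional}(a) bounds the second moment of the first integral by $Ct\int_0^t(\cH+1/N)$. Proposition \ref{consistency} bounds the first moment of the second integral by $C\int_0^t(\cH+N^{-\theta})$. Markov's inequality and the finiteness of $\mathcal F$ complete the proof.
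\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\cH\le C$ by Lemma \ref{evolution}, we may assume that $N$ is large. We write $V_t=V_{t\wedge\tau}+(V_t-V_{t\wedge\tau})$ and estimate the two parts.

\emph{Before the stopping time.} On $\{\tau=0\}$ we have $V_{t\wedge\tau}=0$. On $\{\tau>0\}$, apply It\^o's formula to $\cA w/N$. The definition of $\psi$ and the identity $\langle\bar\varphi_w,\brho\rangle=0$ give
\[
V_{t\wedge\tau}=\frac{R_{w(0)}(X_0)-R_{w(t\wedge\tau)}(X_{t\wedge\tau})}N+\int_0^{t\wedge\tau}\Big(\frac{R_{\partial_tw}}N+\mathcal E_w\Big)\ud t'+M_t,
\]
where $M$ is a martingale starting from zero. By Theorem \ref{logest} and \eqref{R0}, on $\cG$ we have
\[
|R_w|\lesssim Nr^2,\qquad|R_{\partial_tw}|\lesssim e^{-ct}r^2(N+|X|^2).
\]
Since $\|w(t)\|_*\lesssim e^{-ct}$, Proposition \ref{consistency} and \eqref{scales} give
\begin{equation}\label{before}
|\E V_{t\wedge\tau}|\lesssim N^{-\theta}+\int_0^te^{-ct'}\cH(t')\ud t' .
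\end{equation}

\emph{After the stopping time.} We use only the bound $|w|+|\psi|\lesssim e^{-ct}(1+|x|^2)$. By \eqref{second}, for $t'\ge\tau$ the conditional expectation of $|X_{t'}|^2$ given the past at time $\tau$ is at most $|X_\tau|^2+dN$. Hence
\[
\E|V_t-V_{t\wedge\tau}|\lesssim\E\big[\one_{\tau\le t}\,e^{-c\tau}(1+|X_\tau|^2/N)\big].
\]
If $\tau>0$, then $|X_\tau|^2\le C_1N$. For the event $\{\tau=0\}$ we use $\E(|X_0|^2/N-C_1)_+\le\E Y_0^2\lesssim1/N$, with $Y$ as in \eqref{tau3}. Thus, by Lemma \ref{exit},
\begin{align}
\E|V_t-V_{t\wedge\tau}|&\lesssim\frac1N+\E\big[\one_{\tau\le t}\,e^{-c\tau}\big]\notag\\
&=\frac1N+e^{-ct}\PP(\tau\le t)+c\int_0^te^{-ct'}\PP(\tau\le t')\ud t'\notag\\
&\lesssim N^{-\theta}+\int_0^te^{-ct'/2}\cH(t')\ud t' .\label{after}
\end{align}

Lemma \ref{evolution}, \eqref{before} and \eqref{after} yield
\[
\cH(t)\le CN^{-\theta}+C\int_0^te^{-ct'/2}\cH(t')\ud t' .
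\]
The weight $e^{-ct'/2}$ is integrable on $[0,\infty)$, so Gr\"onwall's lemma gives \eqref{rate}.

The argument applies to every solution in the class of Lemma \ref{regularity}. Each such solution is therefore the $L^1$ limit of the one-particle marginals, which proves uniqueness.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{wp}}

The coefficients are smooth on the set of configurations of distinct points. So there is a unique strong solution up to a lifetime $T^*$. By \eqref{structure}, identity \eqref{second} holds before $T^*$. Hence $|X_t|$ is almost surely bounded on $[0,T\wedge T^*)$ for every finite $T$.

We prove by downward induction on $m\ge2$ that
\[
\inf_{t<T\wedge T^*}I_S(X_t)>0\quad\text{almost surely whenever }|S|=m .
\]
The case $m=2$ then gives $T^*=\infty$.

Fix $S$ with $|S|=m$, and let $a>0$. Stop the process when $I_{S'}\le a^2$ for some set $S'$ with $m+1$ elements. If $m=N$, no stopping is needed. Suppose that $I_S\le a^2/16$ before this time. The identity
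\[
I_{S\cup\{j\}}=I_S+\tfrac m{m+1}|x_j-x_S|^2
\]
shows that all particles outside $S$ are at distance at least $3a/4$ from $x_S$. Their force field is thus Lipschitz on $\overline B(x_S,a/4)$, which contains the particles of $S$.

Since $\sum_{i\in S}(x_i-x_S)=0$, this field contributes $O_a(I_S)$ to $\cL I_S$. The internal forces contribute nothing, by \eqref{structure}. Therefore $\cL I_S=2d(m-1)+O_a(I_S)$. As $|\nabla I_S|^2=4I_S$ and $d(m-1)\ge2$,
\[
\cL(-\log I_S)=-\frac{2d(m-1)-4}{I_S}+O_a(1)\le C_a .
\]

Choose a smooth function $\Psi\ge0$ on $(0,\infty)$ with $\Psi(I)=-\log I$ near $0$ and $\Psi(I)=0$ for $I\ge a^2/16$. Then $\cL\Psi(I_S)\le C_a'$ before the stopping time. So $\Psi(I_S(X_t))+C_a'(T-t)$ is a nonnegative local supermartingale up to the minimum of that time, $T$ and $T^*$. It is almost surely bounded there. Letting $a\downarrow0$ and using the induction hypothesis finishes the proof. \qed

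\subsection{Proof of Lemma \ref{size}}

Only active sets $S$ with $|S|\ge2$ contribute to $R_f$ near $X$, and all of them are contained in $\cN$. Since $X\in\cG$, each index belongs to at most $2^k$ active sets.

Fix such a set $S$. Near $X$, the function $\pi_S$ is a product of at most $2^k$ factors, indexed by active sets $S'\supset S$. We have
\[
|\nabla\chi_{S'}|\le C_kL^{-1}I_{S'}^{-1/2},\qquad|\nabla^2\chi_{S'}|\le C_kL^{-1}I_{S'}^{-1},\qquad|X\cdot\nabla\chi_{S'}|\le C .
\]
Since $I_{S'}\ge I_S$, it follows that
\begin{equation}\label{pi}
|\nabla\pi_S|\le C_kL^{-1}I_S^{-1/2},\qquad|\nabla^2\pi_S|\le C_kL^{-1}I_S^{-1},\qquad|X\cdot\nabla\pi_S|\le C_k .
\end{equation}

Near $X$, the product $\pi_Se_S(f)$ depends on $x_i$ only if $i$ belongs to an active set containing $S$. For such an index, $i\in\cN$ and the particles of $S$ lie in $\overline B(x_i,r_*)$. Each $i$ is involved in this way for at most $4^k$ sets $S$. Fix such an $i$.

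Taylor's formula at $x_S$ has no linear term, because $\sum_{j\in S}(x_j-x_S)=0$. Hence $|e_S(f)|\le C_ka_iI_S$. Direct differentiation gives, for $j\in S$,
\[
\nabla_je_S(f)=\nabla f(x_S)-\nabla f(x_j)+\frac{x_j-x_S}d\Delta f(x_S)+\frac{I_S}{2d|S|}\nabla\Delta f(x_S).
\]
Next, use $\Delta I_S=2d(|S|-1)$ and $\sum_{j\in S}\nabla_jI_S=0$ to get
\[
\Delta e_S(f)=|S|\Delta f(x_S)-\sum_{j\in S}\Delta f(x_j)+\frac{I_S}{2d|S|}\Delta^2f(x_S).
\]
Since $I_S\le kr_*^2\le k\lambda^2$, Taylor's formula now yields
\begin{equation}\label{e}
|e_S(f)|\le C_ka_iI_S,\qquad|\nabla e_S(f)|\le C_ka_iI_S^{1/2},\qquad|\Delta e_S(f)|\le C_ka_iI_S\lambda^{-2}.
\end{equation}

Finally, $X\cdot\nabla I_S=2I_S$ and $\Delta(x\cdot\nabla f)=2\Delta f+x\cdot\nabla\Delta f$. Thus $X\cdot\nabla e_S(f)=e_S(x\cdot\nabla f)$, and
\[
X\cdot\nabla R_f-R_{x\cdot\nabla f}=\sum_{|S|\ge2}(X\cdot\nabla\pi_S)\,e_S(f).
\]
The bounds \eqref{R0}--\eqref{R2} follow from this identity, \eqref{pi}, \eqref{e} and the product rule. \qed

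\end{document}
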